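\documentclass[12pt,reqno]{amsart}
\usepackage[paper=a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\ri}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\ngl}{\mathfrak n}
\newcommand{\hk}{\hat\kappa}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\im}{Im}

\title[Fractal Decimation]{Regularity and Blow-up for Fractally Decimated Navier-Stokes and Euler Equations}
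\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fractal decimation projects the three-dimensional equations of incompressible flow onto a frozen random set of Fourier modes of dimension $D<3$. We study whether its solutions can become singular. Almost surely, the decimated Navier-Stokes equations are globally well-posed for data of any size when $D\le\frac83$. This is exactly the range in which the nonlinearity obeys the two-dimensional Ladyzhenskaya estimate. For the decimated Euler equations the critical dimension is $\frac32$: all smooth solutions are global if $D<\frac32$, and some smooth unforced solutions blow up in finite time if $\frac32<D<3$. For $\frac32<D\le2$, dissipation $(-\Delta)^\alpha$ gives global regularity for all smooth data and forces if and only if $\alpha\ge\frac12$. Regularity follows from counting triads in arbitrary subsets of the random set. Blow-up takes place on an infinite chain of triads that the random set contains as an isolated subsystem.
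\end{abstract}

\maketitle

\section{\bf Introduction}

Fractal Fourier decimation was introduced by Frisch, Pomyalov, Procaccia and Ray \cite{FPPR} and carried over to three dimensions by Lanotte, Benzi, Malapaka, Toschi and Biferale \cite{LBMTB}. One deletes Fourier modes at random, once and for all, and lets the surviving modes interact as in the Navier-Stokes equations. Energy and helicity remain inviscid invariants, yet simulations show that intermittency and vortex stretching are strongly depleted. For this reason it was suggested in \cite[\S4]{LMB} that the decimated equations are more regular than the original ones, and that the presence or absence of blow-up should be examined for them. We decide this question for the Euler equations in every dimension $D\in(0,3)$ except $\frac32$, and for the Navier-Stokes equations when $D\le\frac83$.

Let $\bT^3=(\bR/2\pi\bZ)^3$ and $0<D<3$. The {\bf decimated set} $S\subset\bZ^3\setminus\{0\}$ contains each pair $\pm k$ independently with probability $p_k=p_{-k}$, where
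\be\label{pk}
C_*^{-1}|k|^{D-3}\le p_k\le C_*|k|^{D-3}
\ee
for a constant $C_*$. A ball of radius $M$ then holds about $M^D$ points of $S$. Let $H^s_S$ be the space of real, divergence-free fields $u=\sum_{k\in S}u_ke^{\ri k\cdot x}$ with $\|u\|_s^2:=\sum|k|^{2s}|u_k|^2<\infty$. Let $\mathcal P_S$ be the orthogonal projection onto $H^0_S$ and put $B(u,v):=\mathcal P_S(u\cdot\nabla v)$. The {\bf decimated equations} are
\be\label{dNS}
\partial_tu+B(u,u)+\nu(-\Delta)^\alpha u=f,\qquad u(0)=u^0,
\ee
where $u,u^0,f$ are always understood to lie in the range of $\mathcal P_S$. The Navier-Stokes case is $\nu>0$, $\alpha=1$, and the Euler case is $\nu=0$. Define
\[
\beta:=\max\big\{0,\tfrac32D-3\big\},\qquad \alpha_D:=\tfrac12(1+\beta)=\max\big\{\tfrac12,\tfrac34D-1\big\}.
\]
In all our statements the only randomness is in $S$. The exceptional null set does not depend on $\nu$, $\alpha$, the datum or the force.

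\begin{theorem}[{\bf Global well-posedness}]\label{thm:gwp}
Let $0<D<3$. Almost surely the following hold for all $\nu>0$.
\begin{itemize}
\item[(i)] If $D\le\frac83$ and $\alpha=1$, then for every $u^0\in H^0_S$ and $f\in L^2_{loc}([0,\infty);H^{-1}_S)$, equation \eqref{dNS} has exactly one weak solution in $L^\infty_{loc}([0,\infty);H^0_S)\cap L^2_{loc}([0,\infty);H^1_S)$. It is continuous in $H^0_S$ and satisfies the energy equality.
\item[(ii)] If $\alpha\ge\alpha_D$, in particular if $D\le\frac83$ and $\alpha=1$, then for all smooth $u^0$ and $f$ there is a unique global smooth solution. For $f=0$ and $s>0$,
\be\label{Hs}
\sup_{t\ge0}\|u(t)\|_s^2\le\|u^0\|_s^2\exp\big(C\nu^{-2}\|u^0\|_0^2\big),\qquad C=C(S,s,\alpha).
\ee
\end{itemize}
\end{theorem}

The proof is in \S\ref{ss:gwp}. The range $D\le\frac83$ includes the value $D=2.5$ simulated in \cite{LBMTB}. The number of surviving modes alone would give only $D\le2$. The improvement comes from the scarcity of triads in $S$, through the following estimates. We write $\Lambda=(-\Delta)^{1/2}$.

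\begin{theorem}[{\bf Trilinear estimates}]\label{thm:tri}
Let $0<D<3$. Almost surely, for $s>0$, $\alpha\ge\alpha_D$ and smooth $u,v,w\in H^0_S$,
\be\label{comm}
|\ip{\Lambda^sB(u,u),\Lambda^su}|\le C(S,s,\alpha)\,\|u\|_\alpha\|u\|_s\|u\|_{s+\alpha},
\ee
and, if $D\le\frac83$,
\be\label{lady}
|\ip{B(u,v),w}|\le C(S)\,\|u\|_{1/2}\|v\|_1\|w\|_{1/2}.
\ee
\end{theorem}

Estimate \eqref{lady} is the one that underlies the theory of the Navier-Stokes equations on $\bT^2$. We show in Appendix \ref{app:opt} that it almost surely fails for $D>\frac83$. The next two theorems locate the critical dimension of the inviscid problem.

\begin{theorem}[{\bf Regularity without viscosity}]\label{thm:low}
Let $0<D<\frac32$. There is $\vartheta=\vartheta(D)$ such that almost surely, for all $\nu,\alpha\ge0$ and all smooth $u^0,f$, equation \eqref{dNS} has a unique global smooth solution, and
\[
\|u(t)\|_s\le C(S,s)\Big(\|u^0\|_{\vartheta s}+\int_0^t\|f\|_{\vartheta s}\,\rd t'\Big),\qquad s,t\ge0.
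\]
\end{theorem}

\begin{theorem}[{\bf Finite-time blow-up}]\label{thm:blow}
Let $\frac32<D<3$. Almost surely, for all $s>0$, $\nu\ge0$ and $0\le\alpha<\frac12$, there exist $T>0$, a smooth datum $u^0$ and a force $f\in C^\infty([0,\infty)\times\bT^3)$ such that the solution of \eqref{dNS} is smooth on $[0,T)$ and
\[
\lim_{t\uparrow T}\|u(t)\|_s=\infty .
\]
For the Euler equations $(\nu=0)$ the force is zero.
\end{theorem}

These are proved in \S\ref{ss:low} and \S\ref{ss:blow}. For $\frac32<D\le2$ we have $\alpha_D=\frac12$, so Theorem \ref{thm:blow} shows that the range of $\alpha$ in Theorem \ref{thm:gwp}(ii) is sharp.

\begin{remark}
We leave open the Euler equations at $D=\frac32$, and the range $\frac12\le\alpha<\alpha_D$ for $D>2$. The latter contains the Navier-Stokes equations with $\frac83<D<3$. For $\nu>0$ our singular solutions use a force.
\end{remark}

\subsection{Literature}
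Earlier work on fractal decimation is numerical or phenomenological; see \cite{FPPR,LBMTB,LMB,BBBLR} and the recent study \cite{KMMRR} of the dissipative anomaly. We know of no earlier regularity or blow-up theorem specific to this model. Lions' argument \cite{Lions} applies to every set of modes when $\alpha\ge\frac54$, which is the limit of $\alpha_D$ as $D\to3$.

The closest rigorous results concern deterministic projections. Biferale and Titi \cite{BT} proved global regularity when only one sign of helicity is kept, using helicity as a coercive quantity. It is not coercive for \eqref{dNS}. Miller \cite{Miller} restricted the equations to an explicit lacunary set of modes, with one prescribed polarisation per mode, and proved unforced blow-up for $\nu=0$ and for $\alpha<\log3/(6\log2)$. Tao \cite{Tao} obtained blow-up with the full Laplacian for a specially averaged nonlinearity. In our problem the modes cannot be chosen and both polarisations are present. For the undecimated equations, unforced Euler blow-up and smoothly forced Navier-Stokes blow-up were announced by OpenAI in 2026; see \cite{ABC,Zheng,LR} and the references there. Those results do not pass to \eqref{dNS}, since $\mathcal P_S$ does not map solutions to solutions and destroys the transport structure.

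Two-dimensional estimates for a restricted nonlinearity were derived from lattice point counts by Babin, Mahalov and Nicolaenko \cite[Lemma 3.1]{BMN} for resonant triads of rotating fluids, and by Cheng and Sakellaris \cite[Lemma 3.1]{CS} for near-resonant ones. We use this scheme. Their lemmas take as input the number of triads through one wavevector. In $S$ that number is about $M^{2D-3}$ at frequency $M$, which would reach only $D=\frac52$, so we count triads between arbitrary subsets instead. On a single dyadic shell, the exponent $\beta$ also follows from Bourgain's theorem on random $\Lambda(p)$ sets \cite{Bourgain} and the inequalities of H\"older and Bernstein. Our elementary count gives almost surely one constant for all shells, as the endpoints require. Union bounds over sampled sumsets are familiar from the study of random Cayley graphs \cite{Green,AP}.

The timing of our singular solutions follows Palasek's blow-up for the Obukhov shell model \cite{Palasek}. Each scale amplifies a tiny seed at the next, ever faster, and the force only switches off viscosity on modes that are still dormant. Layered amplification also appears in \cite{CMZ}. The reduction of one triad to a planar flow and a passive scalar is in \cite{Moffatt}, and the step that raises the frequency is a discrete relative of the short-wave instabilities of \cite{FV,LH}.

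\subsection{Outline}
The equations of a triad are recorded in \S\ref{s:triad}. In \S\ref{s:count} we count triads in subsets of $S$, deduce a restricted convolution estimate, and show that $S$ splits into finite clusters when $D<\frac32$.

Blow-up occupies \S\ref{s:find} and \S\ref{s:dyn}. A single mode cannot exponentially amplify two shorter waves, but a nearly steady triad can amplify three much shorter waves whose differences it forms. The six modes involved have three free wavevectors, so the expected number of such configurations near frequency $N$ is about $N^9N^{6(D-3)}$. This is large exactly when $D>\frac32$. In \S\ref{s:find} we join such configurations by long chains of triads and find the resulting infinite structure in $S$. In \S\ref{s:dyn} we estimate the dynamics on it. The theorems are proved in \S\ref{s:proofs}. Appendix \ref{app:av} contains an averaging lemma, and Appendix \ref{app:opt} shows the optimality of $\frac83$ in \eqref{lady}.

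\section{\bf Equations of a Triad}\label{s:triad}

We write $\ip{u,v}$ for the mean of $u\cdot v$, and $P_k$ for the projection of $\bR^3$ onto the plane orthogonal to $k$. For smooth $u,v,w\in H^0_S$,
\be\label{conv}
\ip{B(u,v),w}=\sum_{k+m+n=0}\ri\,(u_k\cdot m)(v_m\cdot w_n),\qquad |u_k\cdot m|\le\min\{|m|,|n|\}\,|u_k| ,
\ee
the inequality being due to $u_k\cdot m=-u_k\cdot n$. Collinear triples contribute nothing. A {\bf triad} is a non-collinear triple $(k,m,n)$ with sum zero, identified with its permutations and its negative.

The singular solutions will be odd: $u_k=\ri U_k$ with $U_k\in\bR^3$, $U_k\cdot k=0$ and $U_{-k}=-U_k$. The nonlinearity preserves this class, and a triad $(k,m,n)$ contributes to $\dot U_n$ the term
\be\label{term}
-P_n\big[(U_k\cdot m)U_m+(U_m\cdot k)U_k\big],
\ee
of size at most $2|n||U_k||U_m|$.

Let $z$ be a unit normal to the plane of the triad and $\kappa^\perp=z\times\kappa$. Given a scale $N$, write
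\[
U_\kappa=v_\kappa\,\kappa^\perp/N+\theta_\kappa z\quad(\kappa=k,m,n),\qquad \Gamma:=m^\perp\cdot k/N .
\]
The number $\Gamma$ is invariant under cyclic permutations of $(k,m,n)$. Since $U_k\cdot m=-\Gamma v_k$ and $U_m\cdot k=\Gamma v_m$, the term \eqref{term} becomes
\be\label{triad}
\dot v_n=\Gamma\,\frac{|k|^2-|m|^2}{|n|^2}\,v_kv_m,\qquad \dot\theta_n=\Gamma\,(v_k\theta_m-v_m\theta_k),
\ee
and cyclically. When $k$ is regarded as driving $m$ and $n$, we put
\[
p:=\frac{|k|^2-|m|^2}{|n|^2},\quad \tilde p:=\frac{|n|^2-|k|^2}{|m|^2},\quad v:=v_n+\ri v_m,\quad\theta:=\theta_n+\ri\theta_m ,
\]
so that
\be\label{driven}
\dot v_n=\Gamma p\,v_kv_m,\qquad\dot v_m=\Gamma\tilde p\,v_kv_n,\qquad\dot\theta=-\ri\Gamma(v_k\theta-\theta_kv).
\ee
If $p,\tilde p>0$, the first two equations are diagonalised by
\be\label{ypm}
y_\pm:=\tfrac12\big(v_n\pm\sqrt{p/\tilde p}\;v_m\big),\qquad\dot y_\pm=\pm\sigma y_\pm,\qquad\sigma:=\Gamma\sqrt{p\tilde p}\;v_k .
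\ee

\section{\bf Triad Counting and Restricted Convolution}\label{s:count}

In this section $M$ is a power of $2$, $\rho:=C_*M^{D-3}$, and $S_M:=\{k\in S:M\le|k|\le M^{10}\}$. We use Chernoff's bound in the following form: a sum of independent Bernoulli variables with mean at most $\mu$ exceeds $t\ge\mu$ with probability at most $(e\mu/t)^t$. With the Borel-Cantelli lemma it gives, almost surely,
\be\label{card}
\#\{k\in S:|k|<2M\}\le C(S)M^D\qquad\text{for all }M.
\ee

\subsection{Triads between arbitrary subsets}

\begin{lemma}\label{lem:sumset}
There is $C_0\ge1$ such that almost surely, for all large $M$ and all nonempty sets $X,Y$ of lattice points in the ball $\{|k|\le M^{10}\}$,
\be\label{sumset}
|(X+Y)\cap S_M|\le C_0\Big(\rho|X||Y|+(|X|+|Y|)\log\big(2\min\{|X|,|Y|\}\big)\Big).
\ee
\end{lemma}

\begin{proof}
Let $a=|X|\le b=|Y|$. For $M\ge32$ there are at most $M^{62b}$ pairs of sets of these sizes. For one such pair, the number of pairs $\pm k\subset S_M$ that meet $X+Y$ has mean at most $\rho ab$. Apply Chernoff's bound with $t=C(\rho ab+b\log2a)$ and $C$ large.

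If $a\le M^{(3-D)/2}$, then $e\rho ab/t\le M^{-(3-D)/2}$ and $t\ge Cb\log2$. Otherwise $e\rho ab/t\le e^{-1}$ and $t\ge\frac12C(3-D)b\log M$. In both cases the probability of exceeding $t$ is at most $M^{-64b}$. Hence \eqref{sumset} fails with probability at most $\sum_b bM^{-2b}\lesssim M^{-2}$, which is summable in $M$.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose \eqref{sumset} holds at scale $M$. Let $X,Y,Z\subset S_M$ have sizes $a\le b\le c$. Then the number of $(k,m,n)\in X\times Y\times Z$ with $k+m+n=0$ is at most a constant times
\[
F(a,b,c):=\Phi(a)\,b^{3/4}c^{1/4},\qquad\Phi(a):=\rho a+a^{1/4}.
\]
\end{lemma}

\begin{proof}
Assume $a\ge1$, and let $r$ be the least number of such triples through a point of $Z$. We claim
\be\label{mindeg}
r\lesssim\Phi(a)\,b/c .
\ee
We may assume $r\ge1$. Put $h=\log2a$, $q=\max\{1/r,1/(4C_0h)\}$ and $\tilde q=1/(qr)$, so that $q,\tilde q\le1$. Keep each point of $X$ with probability $q$ and each point of $Y$ with probability $\tilde q$, all independently, and call the resulting sets $X',Y'$.

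Distinct triples through a given $n\in Z$ have distinct $k$ and distinct $m$. Hence $-n\in X'+Y'$ with probability at least $1-(1-1/r)^r\ge\frac12$. Taking the expectation of \eqref{sumset} for $X',Y'$ gives
\[
\frac c2\le C_0\Big(\frac{\rho ab}r+h(qa+\tilde qb)\Big)\le\frac a4+\frac{C_0}r\big(\rho ab+ha+4C_0h^2b\big).
\]
Since $a\le c$ and $h^2\lesssim a^{1/4}$, this proves \eqref{mindeg}.

Now delete from $Z$ a point that lies in $r$ triples, and sort the three sizes again. The new sizes are $(a,b,c-1)$ if $c>b$, they are $(a,b-1,b)$ if $c=b>a$, and they are $(a-1,a,a)$ if $c=b=a$. In each case $F$ drops by at least $\Phi(a)b/(4c)$, by concavity. The lemma follows by induction on $a+b+c$.
\end{proof}

\begin{proposition}\label{prop:conv}
Almost surely, for all dyadic $M_1\le M_2\le M_3$ and all $f_i\ge0$ supported in $\{k\in S:M_i\le|k|<2M_i\}$,
\be\label{restricted}
\sum_{k+m+n=0}f_1(k)f_2(m)f_3(n)\le C(S)\,M_1^\beta\Big(\frac{M_3}{M_1}\Big)^{1/6}\prod_{i=1}^3\|f_i\|_{\ell^2}.
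\ee
\end{proposition}

\begin{proof}
Let $M=M_1$ and $\|f_i\|_{\ell^2}=1$. The sum is at most $\|f_1\|_{\ell^1}\lesssim M^{3/2}$. This suffices if $M$ is bounded or $M^{10}<2M_3$. So we may assume that all supports lie in $S_M$ and that \eqref{sumset} holds.

Arrange the support of $f_i$ by decreasing value. Let $X_{i,j}$ be the set of points with rank in $[2^j,2^{j+1})$, and let $x_{i,j}=2^{j/2}\max_{X_{i,j}}f_i$. Then $\sum_jx_{i,j}^2\le2$. By Lemma \ref{lem:count} and the monotonicity of $F$, three such sets with indices $j_1\le j_2\le j_3$ contribute at most a constant times
\[
x_{1,j_1}x_{2,j_2}x_{3,j_3}\,\big(\rho\,2^{j_1/2}+2^{-j_1/4}\big)\,2^{-(j_3-j_2)/4}.
\]
The other orderings of the indices give the same bound with the roles permuted. In every ordering the smallest index $j$ satisfies $2^j\lesssim M^D$, by \eqref{card}. Sum over the smallest index first, and use the Cauchy-Schwarz inequality for the other two. The total is $\lesssim1+\rho M^{D/2}\lesssim M^\beta$.
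\end{proof}

\subsection{Finite clusters}
Join two pairs $\pm k,\pm m\subset S$ if they belong to a common triad in $S$. The connected components are called {\bf clusters}.

\begin{lemma}\label{lem:cluster}
Let $D<\frac32$. There is $\vartheta=\vartheta(D)$ such that almost surely any two modes $k,m$ of the same cluster satisfy $|m|\le C(S)|k|^\vartheta$. In particular all clusters are finite.
\end{lemma}

\begin{proof}
Let $\delta=3-2D$ and fix an integer $h\ge4/\delta$. By \eqref{pk},
\be\label{pp}
\sum_{m\ne0,-k}p_mp_{k+m}\lesssim|k|^{-\delta},\qquad\sum_{|m|\ge R}p_mp_{k+m}\lesssim R^{-\delta}\quad(R\ge2|k|).
\ee
The expected number of triads in $S$ with two modes satisfying $|m|\ge2|k|^h$ is therefore $\lesssim\sum|k|^{-4}<\infty$. So almost surely $|m|\le C(S)|k|^h$ within every triad.

Next consider sequences made of a mode $k$ and $h$ triads in $S$ whose modes are all at least as long as $k$. We require that each triad contain, up to sign, a mode that has already appeared and a mode that has not. Adding a triad with two new modes multiplies the expected number of sequences by $O(|k|^{-\delta})$, by \eqref{pp}. A triad with one new mode can be added in boundedly many ways, each with probability $O(|k|^{D-3})\le O(|k|^{-\delta})$. The expected number of sequences is thus $\lesssim\sum|k|^{-h\delta}<\infty$, and almost surely there is $R$ such that none has $|k|\ge R$.

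It follows that a component formed by triads lying in $\{|k|\ge R\}$ has at most $2h$ pairs, since otherwise we could grow a sequence from its shortest mode. By the first paragraph, only finitely many triads have a mode shorter than $R$. So all clusters are finite, and all but finitely many have at most $2h$ pairs. Take $\vartheta=h^{2h}$.
\end{proof}

\section{\bf Finding a Cascade in the Random Set}\label{s:find}

In this section and the next, $\frac32<D<3$. Fix an integer $J\ge3$ with $J(2D-3)\ge3$, put $Q=2J+2$, and let $A\ge3Q$ be an integer. A small $\zeta=\zeta(J)>0$ will be chosen in \S\ref{ss:apriori}. The construction has generations $g\ge g_0$, where $g_0$ is large. For generation $g$ set
\be\label{param}
L=g!,\qquad N=\prod_{i<g}(i!)^A,\qquad\mu_j=L^{-3-2(J-j)}\quad(1\le j\le J).
\ee
We omit $g$ from the notation, and \emph{a prime marks generation $g+1$}. Thus $N'=L^AN$ and $L=N^{o(1)}$, where $o(1)$ refers to $g\to\infty$.

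\subsection{Links and triangles}
We first define ideal positions $\bar k_0,\dots,\bar k_J\in\bR^3$. Each generation starts from orthonormal vectors $w,e$, which are arbitrary for $g=g_0$. Let $z_0=w\times e$, $\bar k_0=Nw$, and
\[
\bar m_j=-\mu_j\,z_0\times\bar k_{j-1},\qquad\bar k_j=-\bar k_{j-1}-\bar m_j\qquad(1\le j<J).
\]
Put $e_j=z_0\times\bar k_j/|\bar k_j|$ for $0\le j<J$, so that $e_0=e$. These triads are thin and right-angled.

The last triad is nearly equilateral and lies in a tilted plane. Let $\hk_0=\bar k_{J-1}/|\bar k_{J-1}|$, and choose a unit vector $z\perp\hk_0$ with $z\times\hk_0+z=\sqrt2\,e_{J-1}$. Choose $\bar m_J,\bar k_J\perp z$ with $\bar k_{J-1}+\bar m_J+\bar k_J=0$ and
\[
|\bar m_J|^2=(1-\mu_J)|\bar k_{J-1}|^2,\qquad|\bar k_J|^2=(1+\mu_J)|\bar k_{J-1}|^2,\qquad(z\times\bar m_J)\cdot\bar k_{J-1}>0 .
\]
The next generation starts from
\be\label{next}
w'=\sqrt{1-\zeta^2}\;z\times\hk_0-\zeta z,\qquad e'=\zeta\,z\times\hk_0+\sqrt{1-\zeta^2}\;z .
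\ee

A {\bf cascade} is a choice of lattice points $k_j$ with $|k_j-\bar k_j|\le\mu_1^3N$, for $0\le j\le J$ and every generation. It determines a set of modes, grouped in consecutive {\bf blocks}. The first block is the single mode $k_0$ of generation $g_0$. Each generation then contributes $J+1$ blocks.
\begin{itemize}
\item Block $j\le J$ is the {\bf link} $\{m_j,k_j\}$, where $m_j=-k_{j-1}-k_j$. Its triad is $(k_{j-1},m_j,k_j)$.
\item Block $J+1$ is the {\bf triangle} $\{q_0,q_1,q_2\}$, defined with indices modulo $3$ by
\[
q_0=k_0',\qquad q_{l+2}=q_{l+1}+\kappa_l,\qquad(\kappa_0,\kappa_1,\kappa_2):=(k_{J-1},m_J,k_J).
\]
Its three triads are $(\kappa_l,q_{l+1},-q_{l+2})$.
\end{itemize}
We call these the \emph{listed} triads. Each has two modes in its own block and one mode, its {\bf pump}, in an earlier block. Let $\cT$ consist of all the modes and their negatives. The cascade is {\bf closed} in $S$ if $\cT\subset S$ and every triad in $S$ with two modes in $\cT$ is listed.

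The ideal vectors $\pm\bar k_j,\pm\bar m_j$ of one generation are $\gtrsim\mu_1N$ apart, their lengths lie in $[\mu_1N,2N]$, and $N\ll\mu_1'^3N'$. This gives the following {\bf separation property}. A mode of one cascade can equal, up to sign, a mode of another only if they are the same $k_j$, the same $m_j$, or vertices of the same triangle, and then the sign is $+$.

For link $j$ we use the notation of \S\ref{s:triad} with $(k,m,n)=(k_{j-1},m_j,k_j)$. We choose its normal within $o(1)$ of $z_0$ if $j<J$, and of $z$ if $j=J$. Since the errors $\mu_1^3N$ are $o(\mu_j^2N)$, up to factors $1+o(1)$ we have
\be\label{coeff}
\Gamma\sim\mu_jN,\quad p\sim\tilde p\sim1\quad(j<J);\qquad\Gamma\sim\tfrac{\sqrt3}2N,\quad p\sim\tilde p\sim\mu_J\quad(j=J).
\ee

\subsection{A second moment argument}

\begin{proposition}\label{prop:find}
Almost surely, $S$ contains closed cascades with arbitrarily large $g_0$.
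\end{proposition}

\begin{proof}
It suffices to show that a closed cascade exists with probability tending to $1$ as $g_0\to\infty$. Consider cascades cut off after the triangle of generation $g_1$. Cutting a closed cascade leaves it closed, and each block has finitely many choices. By K\"onig's lemma it is therefore enough to bound the probability for these finite cascades uniformly in $g_1$.

Each block has one free vector, namely $k_j$ or $q_0$. Let $\omega$ be a random cascade in which the free vectors are independent and uniform in their balls. Define functions of $S$ by
\[
Z=\bE_\omega\Big[\mathbf 1_{\{\cT\subset S\}}\prod_{\pm\kappa\subset\cT}p_\kappa^{-1}\Big],\qquad
Z_*=\bE_\omega\Big[\mathbf 1_{\{\omega\text{ is closed in }S\}}\prod_{\pm\kappa\subset\cT}p_\kappa^{-1}\Big].
\]
Since $Z_*\le Z$, we have $\bP(Z_*>0)\ge(\bE Z_*)^2/\bE Z^2$. For the blocks of generation $g$, each ball has at least $V=N^{3-o(1)}$ lattice points, and $p_\kappa^{-1}\le P=N^{3-D+o(1)}$. Put $\iota=P^2/V=N^{3-2D+o(1)}$. Our choice of $J$ gives $P\iota^J\le1$.

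\emph{First moment.} A cascade contained in $S$ is closed unless three elements of $\cT$ have sum zero without being listed, or $S$ meets $(\cT+\cT)\setminus\cT$. Consider a signed sum of two or three modes as a linear form in the free vectors, and let $x$ be the free vector of the latest block involved. Every mode of that block contains $x$ with coefficient $\pm1$. So $x$ can cancel only between exactly two modes of that block, and their signed sum is then zero or $\pm$ the pump of their triad. Apart from these cases $x$ appears in the form.

If $x$ cancels in a sum of three, the sum vanishes only for a listed triad, because the modes are distinct up to sign. If $x$ appears, a sum of three vanishes with probability at most $1/V$. The average of $p_\kappa$ over the nonzero values $\kappa$ of a sum of two in which $x$ appears is $\lesssim V^{(D-3)/3}$. There are $O(g^2)$ forms whose latest block is in generation $g$. Hence
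\[
\bE Z_*\ge1-C\sum_{g\ge g_0}g^2V^{(D-3)/3},
\]
and the right-hand side tends to $1$.

\emph{Second moment.} We have $\bE Z^2=\bE_\omega\bE_{\tilde\omega}\prod p_\kappa^{-1}$, the product being over the pairs $\pm\kappa$ common to two independent cascades. Fix $\omega$ and reveal $\tilde\omega$ block by block. Let $W_j$ be the factor of the product coming from block $j$ of a given generation. By separation, conditionally on the earlier blocks,
\[
\bE W_j\le1+2\iota\quad(j\le J),\qquad\bE W_{J+1}\le1+9\iota+9P\iota\,\mathbf 1_{\{\tilde k_J=k_J\}}.
\]
For the second bound, note that two triangles with the same three vertices have the same sides, so that $\tilde k_J=k_J$.

If $\tilde k_J=k_J$, then either $\tilde k_j=k_j$ for all $1\le j\le J$, or there is $j\ge2$ with $\tilde k_j=k_j$ and $\tilde k_{j-1}\ne k_{j-1}$. In the latter case $\tilde m_j\ne m_j$, so $W_j\le P$. Therefore, conditionally on the earlier generations,
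\[
\bE\big[\mathbf 1_{\{\tilde k_J=k_J\}}W_1\cdots W_J\big]\le\iota^J+J(1+2\iota)^JP/V\lesssim1/P .
\]
Each generation thus contributes a factor $1+O(\iota)$, and so does the first block. Hence $\bE Z^2\le\prod_{g\ge g_0}(1+C\iota)$, which tends to $1$.
\end{proof}

\section{\bf Dynamics of the Cascade}\label{s:dyn}

Fix $\nu\ge0$ and $\alpha<\frac12$, and assume $Q/A<1-2\alpha$. Block $j$ of generation $g$ is assigned an amplitude $a_j$ and a growth rate $r_j$:
\begin{gather*}
a_0=N^{-Q/A},\qquad a_j=L^{-j}a_0,\quad r_j=\mu_jNa_{j-1}\quad(1\le j\le J),\\
a_{J+1}=a_0'=L^{-Q}a_0,\qquad r_{J+1}=Na_J^2/a_{J-1}.
\end{gather*}
Then $r_{j+1}=Lr_j$ for $j\le J$, and $r_1'\ge L^2r_{J+1}$. Put $\ell=L/\sqrt g$, so that
\[
\log N\ll\ell\ll L\ll\ell' .
\]
For a large constant $K$, the {\bf window} of block $j$ is $I_j=[t_j,T]$ with $t_j=T-K\ell/r_j$. We also write $I_{J+2}=I_1'$. The time $T\le1$ is chosen so that the first window of generation $g_0$ is $[0,T]$. The windows are nested, and
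\be\label{nested}
r_j|I_{j+1}|=o(1)\quad(1\le j\le J+1),\qquad\nu N'^{2\alpha}=o(r_1/L^2).
\ee

For a mode $\kappa$ of block $j$, let $\chi_\kappa(t)\in[0,1]$ be a rescaling of a fixed smooth cutoff, equal to $0$ for $t\le t_j$ and to $1$ on the second half of $I_j$. For the first block let $\chi_\kappa=1$. Cut a cascade off after generation $g_1$, and for $\lambda\in[0,1]$ consider
\be\label{ODE}
\dot U_\kappa+\nu\chi_\kappa|\kappa|^{2\alpha}U_\kappa=\mathcal D_\kappa+\lambda\mathcal F_\kappa .
\ee
Here $\mathcal D_\kappa$ is the sum of the terms \eqref{term} from the triads of the block of $\kappa$. The {\bf feedback} $\mathcal F_\kappa$ is the sum over the triads in which $\kappa$ is the pump. The state $X_j$ of a block is $(v,\theta)$ for a link and $(U_{q_0},U_{q_1},U_{q_2})$ for a triangle.

The first block starts from $a_0P_{k_0}e$. Every other block has a real parameter $\xi_0$, its {\bf seed}, and a {\bf target} at time $T$:
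\be\label{target}
\begin{aligned}
&\text{link:}&&(y_+,y_-,\theta)(0)=(\xi_0,0,0),&&y_+(T)=a_j;\\
&\text{triangle:}&&X_{J+1}(0)=(\xi_0P_{q_0}e',0,0),\qquad&&U_{q_0}(T)\cdot e'=a_0'.
\end{aligned}
\ee
We look for solutions such that, for all these blocks,
\be\label{boot}
|X_j(t)|\le Ka_j\big(e^{-r_j(T-t)/K}+e^{-\ell}\big),\qquad0\le t\le T .
\ee

\begin{proposition}\label{prop:apriori}
There are $\zeta$ and $K$, depending only on $J$, such that the following holds for large $g_0$, all $g_1$ and all $\lambda\in[0,1]$. A solution of \eqref{ODE}, \eqref{target} that satisfies \eqref{boot} satisfies it with strict inequality.

If $\lambda=0$, then \eqref{boot} need not be assumed. Moreover, in that case, if all earlier blocks meet their targets, then the left-hand side of the target of a block is a nonzero multiple of its seed.
\end{proposition}

The proof goes through the blocks in order and is completed in \S\ref{ss:apriori}. We use \eqref{boot} only to handle feedback, hence only when $\lambda>0$. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ do not depend on $K$ unless this is indicated. The rate in $o(\cdot)$ may depend on all fixed parameters, but not on $g_1$, $\lambda$, $t$ or the solution. A quantity bounded by $N^Ce^{-2\ell}$ is called {\bf negligible} and denoted by $\ngl$.

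For $0\le j<J$, we say that $U_{k_j}$ is {\bf $\eta$-aligned} if there is a function $0\le x(t)\lesssim a_j$, equal to $a_j$ on $I_{j+1}$, such that
\be\label{aligned}
|U_{k_j}(t)-x(t)e_j|\le\eta\,x(t)+N^{-2},\qquad0\le t\le T .
\ee

\subsection{Feedback}

\begin{lemma}\label{lem:feed}
\textup{(a)} The feedback exerted by block $j$ is negligible on $[0,t_j]$.

\textup{(b)} The feedback exerted by a link $j<J$ has $L^1(0,T)$ norm $o(a_{j-1})$. So has the feedback of link $j=J$ on the component $v_k$ of its pump. The feedback exerted by the triangle has $L^1(0,T)$ norm $o(a_J)$.

\textup{(c)} Suppose the pump of link $j$ is $O(a_{j-1})$. On $I_{j+1}$, the variable $v$ of this link varies by $o(a_j+|v(t_{j+1})|)$. If $j<J$, the whole state varies by $o(a_j+|X_j(t_{j+1})|)$.
\end{lemma}

\begin{proof}
Here feedback includes the factor $\lambda$. By \eqref{term} it is $O(N|X_j|^2)$, so (a) follows from \eqref{boot}. For the link terms in (b), \eqref{triad} and \eqref{coeff} give the better bound $O(\mu_jN|X_j|^2)$. Since $\int|X_j|^2\lesssim_Ka_j^2/r_j$, their norm is $\lesssim_Ka_j^2/a_{j-1}$. For the triangle the norm is $\lesssim_KL^{2J+1-2Q}a_J$.

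In the equations concerned in (c), the linear terms have coefficients $O(r_j)$, and $r_j|I_{j+1}|=o(1)$. This proves (c) for $\lambda=0$. For $\lambda>0$ these terms contribute $o(a_j)$ by \eqref{boot}. By (b) so does the feedback, with one exception: the action of link $J$ on the component $\theta_k$ of its pump $k=k_{J-1}$.

For that term, work in the variables of link $J$. By \eqref{triad}, its triad conserves $\theta_k^2+\lambda|\theta|^2$. All other terms change this quantity by $o(a_{J-1}^2)$ on $I_J$, and $|\theta|=o(a_{J-1})$. So $\theta_k^2$ varies by $o(a_{J-1}^2)$. Since $\theta_k$ is continuous, it varies by $o(a_{J-1})$.
\end{proof}

\subsection{Links}

\begin{lemma}\label{lem:link}
There are absolute constants $\eta_0,c_1,C_1>0$ with the following property. Let $K$ be large, fix $0<\eta\le\eta_0$, and suppose $U_{k_{j-1}}$ is $\eta$-aligned. Then there is a nondecreasing function $y$, equal to $0$ before $t_j$ and to $a_j$ on $I_{j+1}$, such that
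\be\label{linkv}
\begin{gathered}
a_je^{-C_1r_j(T-t)}\le y(t)\le2a_je^{-c_1r_j(T-t)}\quad\text{on }I_j,\\
v=(1+\ri+o(1))\,y+\ngl\quad\text{on }[0,T].
\end{gathered}
\ee
If $j<J$, then $|\theta|\le C_1\eta\,y+\ngl$ and $U_{k_j}$ is $C_1\eta$-aligned. If $j=J$, then $\theta=c\,v+o(y)+\ngl$, where $c=\theta_k(T)/v_k(T)\in[\frac12,2]$.
\end{lemma}

\begin{proof}
By \eqref{aligned}, up to errors $O(\eta x+N^{-2})$ the pair $(v_k,\theta_k)$ equals $(x,0)$ if $j<J$, and $(x,x)/\sqrt2$ if $j=J$. By \eqref{ypm} and \eqref{coeff}, we have $\sigma\ge-O(N^{-1})$ on $[0,T]$ and $\sigma\asymp r_j$ on $I_j$.

\emph{The planar part.} Before $t_{j+1}$ the feedback on this link is negligible. Before $t_j$ there is no dissipation, so $y_-=\ngl$ there. On $[t_j,t_{j+1}]$, by \eqref{nested},
\[
\dot y_\pm=\pm\sigma y_\pm+o(r_j/L^2)(|y_+|+|y_-|)+\ngl .
\]
By Young's inequality, the derivative of $L^{-2}y_+^2-y_-^2$ is at least $-\ngl^2$. Hence
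\be\label{yminus}
|y_-|\le|y_+|/L+\ngl\qquad\text{on }[0,t_{j+1}],
\ee
and $\dot y_+=\tilde\sigma y_++\ngl$ on $[t_j,t_{j+1}]$, with $\tilde\sigma=(1+o(1))\sigma$.

Lemma \ref{lem:feed}(c) and the target now give $y_+=(1+o(1))a_j$ and $y_-=o(a_j)$ on $I_{j+1}$. On $[t_j,t_{j+1}]$ put $y(t)=a_j\exp(-\int_t^{t_{j+1}}\tilde\sigma)$, and integrate the equation for $y_+$ backwards from $t_{j+1}$ to $0$. For large $K$ we have $y(t_j)\le e^{-2\ell}$. We obtain $y_+=(1+o(1))y+\ngl$ on $[0,T]$, which proves \eqref{linkv}.

\emph{The normal part for $j<J$.} In \eqref{driven} the term $-\ri\Gamma v_k\theta$ preserves $|\theta|$, and dissipation decreases it. Thus for $t\le t_{j+1}$,
\[
|\theta(t)|\le\int_0^t\Gamma|\theta_k||v|+\ngl\lesssim\eta\,r_j\int_0^ty+\ngl\lesssim\eta\,y(t)+\ngl .
\]
Lemma \ref{lem:feed}(c) extends this to $I_{j+1}$. Since $n^\perp/N=e_j+o(1)$, alignment holds with $x=y$.

\emph{The normal part for $j=J$.} Before $t_J$ the same integral shows $\theta=\ngl$. On $I_J$, $\theta$ rotates much faster than $v$ grows, and we show that it follows $v$. Let $c(t)=\theta_k/v_k\in[\frac12,2]$. By Lemma \ref{lem:feed}(c) for link $J-1$, we have $c(t)=c(T)+o(1)$. Put
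\[
b=\frac1{1-\ri\sqrt{p\tilde p}}=1+O(\mu_J),\qquad\Theta=\theta-b\,c(t)v,\qquad\phi=v/v_k .
\]
The choice of $b$ gives $-\ri\Gamma v_k(b-1)=\sigma b$. So, apart from dissipation and the feedback of the triangle,
\[
\dot\Theta=-\ri\Gamma v_k\Theta-bc\,(\dot v-\sigma v)-b\,\dot c\,v .
\]
The feedback of this link on $\theta_k$ is $-\lambda\Gamma\im(\bar v\theta)=-\lambda\Gamma\im(\bar v\Theta)+O(\mu_JN|v|^2)$. The last term, all other terms of $\dot\theta_k$, and $\dot v_k$ have $L^1(I_J)$ norm $o(a_{J-1})$, as in Lemma \ref{lem:feed}. Hence $\dot c+\lambda\Gamma\im(\bar\phi\Theta)$ has $L^1(I_J)$ norm $o(1)$.

Apart from dissipation and feedback, $\dot v-\sigma v=O(\sigma|y_-|)$. Also $\int_{I_J}\Gamma v_k|b-1||\phi|^2=o(1)$. Using \eqref{nested}, \eqref{yminus} and the monotonicity of $y$, we arrive at
\[
\dot\Theta=\Gamma v_k\big(-\ri\Theta+\lambda\phi\im(\bar\phi\Theta)\big)+O(R_1|\Theta|+R_2),\qquad\int_{I_J}R_1=o(1),\quad\int_{t_J}^tR_2=o(y(t))+\ngl .
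\]
For constant $\phi$, the main term conserves $\mathcal E=|\Theta|^2+\lambda(\im(\bar\phi\Theta))^2$. Both $\sup_{I_J}|\phi|$ and $\int_{I_J}|\dot\phi|$ are $O(1/L)$, and $\Theta(t_J)=\ngl$. Gr\"onwall's inequality for $\sqrt{\mathcal E}$ gives $\Theta=o(y)+\ngl$.
\end{proof}

\subsection{Triangles}

\begin{lemma}\label{lem:tri}
Let $\zeta$ be small, and suppose Lemma \ref{lem:link} applies to all links of generation $g$. Then $U_{q_0}=U_{k_0'}$ is $C_2\sqrt\zeta$-aligned, with $C_2$ absolute, and
\be\label{trienv}
|X_{J+1}(t)|\le C_\zeta\,a_0'\,e^{-c_\zeta r_{J+1}(T-t)}+\ngl .
\ee
\end{lemma}

\begin{proof}
Put $\tau_l=U_{\kappa_l}\cdot q_{l+1}=U_{\kappa_l}\cdot q_{l+2}$. By \eqref{term}, the triad with pump $\kappa_l$ contributes
\be\label{edges}
\begin{aligned}
&P_{q_{l+2}}\big[\tau_lU_{q_{l+1}}+(U_{q_{l+1}}\cdot\kappa_l)U_{\kappa_l}\big]&&\text{to }\dot U_{q_{l+2}},\\
&P_{q_{l+1}}\big[-\tau_lU_{q_{l+2}}+(U_{q_{l+2}}\cdot\kappa_l)U_{\kappa_l}\big]&&\text{to }\dot U_{q_{l+1}}.
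\end{aligned}
\ee
We regard these terms and the dissipation as a linear system with given coefficients. The feedback from the next link is a forcing term, which we add in Step 5.

\emph{Step 1: before $t_J$.} Here $U_{\kappa_1}$ and $U_{\kappa_2}$ are negligible. If they are dropped, $U_{q_0}$ is constant and the other two modes obey \eqref{driven} with $k=\kappa_0$, $p\sim-1$ and $\tilde p\sim1$. Then the definite form $\tilde pv_n^2-pv_m^2$ is conserved and $|\theta|$ grows at most linearly. So the propagator is $O(N^C)$, and restoring the dropped terms changes it negligibly. In particular, the solution with seed $1$ equals $(e',0,0)+o(1)$ at time $t_J$.

\emph{Step 2: averaging on $I_J$.} Let $\Pi=P_{q_0}$, $Y=(\Pi U_{q_l})_{l=0,1,2}$ and $\Omega=Na_0$. The angles between the $q_l$ are $O(L^{-A})$. For $U\perp q_l$ we therefore have $U=\Pi U+O(L^{-A})|U|$ and $\Pi P_{q_{l\pm1}}U=\Pi U+O(L^{-2A})|U|$. Since $|\tau_l|\lesssim L^A\Omega$ and $|I_J|\le L^{J+3}/\Omega$, the system \eqref{edges} takes the form \eqref{avsys} of Appendix \ref{app:av}, with
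\[
G_l=\Pi U_{\kappa_l}\otimes\kappa_l ,
\]
up to a matrix of $L^1(I_J)$ norm $o(1)$ that includes the dissipation. Here $(U\otimes\kappa)V=(\kappa\cdot V)U$.

Let $\hk_0,\hk_1,\hk_2\perp z$ be the unit vectors with sum zero such that $\kappa_l=N(\hk_l+o(1))$, and put $V_l=z\times\hk_l+cz$. By Lemmas \ref{lem:feed}(c) and \ref{lem:link}, on $I_J$,
\be\label{base}
U_{\kappa_0}=x_0(V_0+o(1)),\qquad U_{\kappa_l}=y(t)(V_l+o(1))+\ngl\quad(l=1,2),
\ee
where $y$ belongs to link $J$ and $x_0\asymp a_{J-1}$ is constant. By \eqref{next}, the numbers $s_l=V_l\cdot w'$ satisfy $s_0=1+O(\zeta)$ and $s_1=s_2=-\frac12+O(\zeta)$. Hence $|\tau|\asymp N'a_{J-1}\ge L^{A-J}\Omega$ and $\tau/|\tau|=(1,0,0)+o(1)$.

By \eqref{ODE} and \eqref{term}, every link mode of this generation has $|\dot U_\kappa|\lesssim_K\Omega a_0$, and $\lambda|\dot U_{q_l}|\lesssim_KL^A\Omega a_0'$. Since $J\ge3$, the equations for the $U_{\kappa_l}$ involve only these modes. Differentiating them gives $|\ddot U_{\kappa_l}|\lesssim_K\Omega^2a_0(1+L^{A-2Q})$. The number $\delta$ of Lemma \ref{lem:av} therefore satisfies
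\[
\delta\lesssim_KL^{4J+3}\big(L^{-A}+L^{-2Q}\big)=o(1).
\]
By that lemma, in a new unknown $Z=(I+o(1))Y$,
\be\label{avg}
\dot Z=\big(\varpi(t)\cJ+\operatorname{diag}(\mathsf M,-\tfrac12\mathsf M,-\tfrac12\mathsf M)+E\big)Z,\qquad\int_{I_J}|E|=o(1),
\ee
where $\cJ$ generates rotations of the last two components.

\emph{Step 3: the averaged matrix.} Insert \eqref{base} in \eqref{Mdef}. Identify the planes orthogonal to $q_0$ and to $w'$ by a rotation close to the identity. This gives
\[
\mathsf M=h(t)(G+o(1))+\ngl,\qquad h=\frac{2s_1s_2}{s_0}\,\frac{Ny^2}{x_0},\qquad G=\sum_{l=0}^2\frac{V_l\otimes\hk_l}{s_l}.
\]
By \eqref{linkv}, $\int_{I_J}h\asymp L$, and $h\asymp r_{J+1}$ for $T-t\le1/r_J$.

Since $\sum\hk_l=0$, the range of $G$ is orthogonal to $w'$. That plane has the orthonormal basis $\hk_0,e'$. In the frame $(\hk_0,z\times\hk_0,z)$ we have $V_0=(0,1,c)$, and the other two pairs $\hk_l,V_l$ are $(-\frac12,\pm\frac{\sqrt3}2,0)$, $(\mp\frac{\sqrt3}2,-\frac12,c)$. Hence
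\[
G\hk_0=(3c+O(\zeta))\,e',\qquad Ge'=-\frac{3\zeta}{2s_1}\,\hk_0=(3+O(\zeta))\,\zeta\,\hk_0 .
\]
So $G$ has real eigenvalues $\pm\gamma$ on this plane, with $\gamma\asymp\sqrt\zeta$. Its eigenvectors are $e_\pm=e'\pm\varepsilon\hk_0$, with $\varepsilon\asymp\sqrt\zeta$. From now on constants may depend on $\zeta$.

\emph{Step 4: the dominant direction.} Use the norm in which $e_\pm$ are orthonormal. Let $\xi$ be the coefficient of $(e_+,0,0)$ in $Z$, and let $Z_*$ be the rest of $Z$. The matrix $\cJ$ is skew in this norm and annihilates the first component, so \eqref{avg} gives
\be\label{cone}
|\dot\xi-\gamma h\xi|\le R|Z|,\qquad\frac{\rd}{\rd t}|Z_*|\le\frac{\gamma h}2|Z_*|+R|Z|,
\ee
where $R=o(1)h+R_1$ and $\int_{I_J}R_1=o(1)$. With Step 1, this bounds the forward propagator on $[0,T]$ by $e^{CL}$.

For the solution with seed $1$, the ratio $\varrho=|Z_*|/\xi$ equals $1+o(1)$ at $t_J$, and $\dot\varrho\le-\frac12\gamma h\varrho+R(1+\varrho)^2$. By a continuity argument, $\xi$ stays positive, $\varrho\le3$, and for $t_J\le t\le\tilde t\le T$,
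\be\label{dom}
\varrho(t)\le2\exp\Big(-\frac\gamma2\int_{t_J}^th\Big)+o(1),\qquad\xi(t)\le2\xi(\tilde t)\exp\Big(-\frac\gamma2\int_t^{\tilde t}h\Big).
\ee

\emph{Step 5: feedback and normalisation.} Before $t_1'$ the forcing is $O(N^Ce^{-2\ell'})$. Since $\ell'\gg L$, its effect is negligible. So up to time $t_1'$ the true solution is a multiple of the one in Step 4, plus $\ngl$.

On $I_1'$ the forcing has $L^1$ norm $o(a_0')$, and $\int_{I_1'}h=o(1)$. By \eqref{cone} and \eqref{dom}, on this window $\xi$ varies by $o(a_0'+|\xi(t_1')|)$, and $|Z_*|$ obeys the same bound. Since $e_+\cdot e'=1$, the target forces $\xi=(1+o(1))a_0'$ and $U_{q_0}=a_0'(e_++o(1))$ on $I_1'$.

Now \eqref{trienv} follows from \eqref{dom}, because $e^{-cL}$ is negligible for every $c>0$. For the same reason, the whole state is negligible until $\int_{t_J}^th$ reaches half of its final value. After that time $\varrho=o(1)$, so $U_{q_0}$ is a nonnegative multiple of $e_++o(1)$, plus $\ngl$. As $\ngl\le N'^{-2}$, this is the required alignment.
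\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}\label{ss:apriori}
We may assume $C_1\ge1$. Choose $\zeta$ so small that $C_1^JC_2\sqrt\zeta\le\eta_0$. By Lemma \ref{lem:feed}(b) and \eqref{nested}, the first block equals $a_0(e+o(1))$ on $[0,T]$, so it is $C_2\sqrt\zeta$-aligned. Lemma \ref{lem:link} then applies to the $J$ links in turn, and Lemma \ref{lem:tri} restores the tolerance $C_2\sqrt\zeta$ for the next generation. By induction, all blocks satisfy
\[
|X_j|\le Ca_je^{-cr_j(T-t)}+\ngl ,
\]
with $C,c>0$ depending only on $J$. Since $\ngl=o(a_je^{-\ell})$, the bound \eqref{boot} is strict once $K>\max\{C,1/c\}$ and $g_0$ is large.

If $\lambda=0$, each block depends linearly on its own seed. The errors $\ngl$ in the planar part of Lemma \ref{lem:link} then vanish, so seed $1$ gives $y_+(T)>0$. For a triangle, seed $1$ gives $U_{q_0}(T)\cdot e'>0$ by \eqref{dom}. \qed

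\section{\bf Proofs of the Main Theorems}\label{s:proofs}

Smooth solutions of \eqref{dNS} are unique for all $\nu\ge0$, because the difference $w$ of two of them satisfies $\frac{\rd}{\rd t}\|w\|_0^2\le2\|\nabla u\|_{L^\infty}\|w\|_0^2$.

\begin{proof}[Proof of Theorem \ref{thm:tri}]
Let $\epsilon\in\{0,1\}$, $a\ge\frac12$ and $2a\ge\epsilon+\beta$. We claim that for $f_1,f_2,f_3\ge0$ supported in $S$,
\be\label{sum}
\sum_{k+m+n=0}\min\{|k|,|m|,|n|\}^\epsilon f_1(k)f_2(m)f_3(n)\lesssim\big\||k|^af_1\big\|_{\ell^2}\big\||k|^af_2\big\|_{\ell^2}\|f_3\|_{\ell^2}.
\ee
Decompose the three functions dyadically, and let $M_1\le M_2\le M_3$ be the three frequencies in increasing order. Only $M_3\le4M_2$ contributes. By Proposition \ref{prop:conv}, the constant for such a piece is
\[
\lesssim M_1^{\epsilon+\beta}(M_3/M_1)^{1/6}\lesssim(M_1M_2)^a(M_1/M_3)^{1/3}.
\]
The product $M_1M_2$ is at most the product of the frequencies of $f_1$ and $f_2$. Sum the geometric series in $M_1$ and use the Cauchy-Schwarz inequality in $M_2\asymp M_3$. This proves \eqref{sum}.

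If $D\le\frac83$, then $\beta\le1$, and \eqref{lady} follows from \eqref{conv} and \eqref{sum} with $\epsilon=0$, $a=\frac12$.

For \eqref{comm}, symmetrising \eqref{conv} in $m,n$ gives
\[
2\ip{\Lambda^sB(u,u),\Lambda^su}=\sum_{k+m+n=0}\ri\,(u_k\cdot m)(u_m\cdot u_n)\big(|n|^{2s}-|m|^{2s}\big).
\]
For every $s>0$ we have $\big||n|^{2s}-|m|^{2s}\big|\lesssim_s|k|\max\{|m|,|n|\}^{2s-1}$. Hence each term is
\[
\lesssim\min\{|k|,|m|,|n|\}\,\max\{|k|,|m|,|n|\}^{2s}\,|u_k||u_m||u_n| .
\]
The two longest wavevectors are comparable, so we may give each of them $s$ derivatives. Now apply \eqref{sum} with $\epsilon=1$, $a=\alpha$, $f_1=|u_k|$ and $f_2=f_3=|k|^s|u_k|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gwp}}\label{ss:gwp}
Galerkin approximations on $\{k\in S:|k|\le R\}$ satisfy the energy identity. This bounds them in $L^\infty H^0\cap L^2H^\alpha$ on finite intervals. For smooth data, \eqref{comm} and Young's inequality give
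\[
\frac{\rd}{\rd t}\|u\|_s^2+\nu\|u\|_{s+\alpha}^2\le C\nu^{-1}\big(\|u\|_\alpha^2\|u\|_s^2+\|f\|_{s-\alpha}^2\big).
\]
By Gr\"onwall's inequality, all Sobolev norms are bounded on finite intervals, uniformly in $R$. A subsequence therefore converges to a global smooth solution. For $f=0$ we have $2\nu\int\|u\|_\alpha^2\le\|u^0\|_0^2$, which yields \eqref{Hs}. This proves (ii).

For (i), the usual compactness argument \cite[Ch.~III]{Temam} gives a weak solution. By \eqref{lady} and interpolation, every weak solution satisfies
\[
|\ip{B(u,u),w}|=|\ip{B(u,w),u}|\lesssim\|u\|_0\|u\|_1\|w\|_1 ,
\]
so $\partial_tu\in L^2_{loc}H^{-1}_S$. A function in $L^2H^1_S$ with derivative in $L^2H^{-1}_S$ is continuous in $H^0_S$ and obeys $\frac{\rd}{\rd t}\|u\|_0^2=2\ip{\partial_tu,u}$; see \cite[Ch.~III, Lemma 1.2]{Temam}. This gives the energy equality. For the difference $w$ of two solutions, it gives
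\[
\frac{\rd}{\rd t}\|w\|_0^2+2\nu\|w\|_1^2=-2\ip{B(w,u),w}\le\nu\|w\|_1^2+C\nu^{-1}\|u\|_1^2\|w\|_0^2,
\]
and uniqueness follows. \qed

\subsection{Proof of Theorem \ref{thm:low}}\label{ss:low}
By Lemma \ref{lem:cluster}, equation \eqref{dNS} splits into one finite system of ordinary differential equations for each cluster $\mathcal C$. The nonlinearity conserves the energy of each cluster. So the part $u_{\mathcal C}$ of the solution exists globally, and
\[
\|u_{\mathcal C}(t)\|_0\le\|u^0_{\mathcal C}\|_0+\int_0^t\|f_{\mathcal C}\|_0\,\rd t' .
\]
Multiply by $\max_{\mathcal C}|k|^s\le C\min_{\mathcal C}|k|^{\vartheta s}$ and take the $\ell^2$ norm over the clusters. This gives the stated bound for every $s$. Smoothness in time follows from the equation. \qed

\subsection{Proof of Theorem \ref{thm:blow}}\label{ss:blow}
Almost surely, Proposition \ref{prop:find} holds for all integers $A\ge3Q$. Given $s,\nu,\alpha$, choose $A$ with $Q/A<\min\{s,1-2\alpha\}$. Then take a closed cascade with $g_0$ large enough for Proposition \ref{prop:apriori}.

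\emph{Choice of the seeds.} Fix $g_1$, and let $\boldsymbol\xi$ be the vector of all seeds. Let $\mathcal O$ be the set of $(\lambda,\boldsymbol\xi)$, with $\lambda\in[0,1]$, for which the solution of \eqref{ODE} exists on $[0,T]$ and satisfies \eqref{boot} strictly. This set is bounded and relatively open. On its closure the solution exists on $[0,T]$ and satisfies \eqref{boot}.

Let $\Psi_\lambda(\boldsymbol\xi)$ be the vector of differences between the two sides of the targets \eqref{target}. By Proposition \ref{prop:apriori}, $\Psi$ has no zero on the relative boundary of $\mathcal O$. The map $\Psi_0$ is triangular, and by the same proposition it has exactly one zero, which is nondegenerate and lies in $\mathcal O$. The Brouwer degree of $\Psi_\lambda$ on the slice of $\mathcal O$ at $\lambda$ does not depend on $\lambda$, by homotopy invariance with variable domain \cite[Ch.~2]{Lloyd}. Hence $\Psi_1$ has a zero in $\mathcal O$.

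Now let $g_1\to\infty$. Each equation has boundedly many terms, and \eqref{boot} is uniform in $g_1$. The Arzel\`a-Ascoli theorem and a diagonal argument give a solution of the infinite system \eqref{ODE}, with $\lambda=1$, that satisfies \eqref{target} and \eqref{boot}.

\emph{The solution and the force.} Put
\[
u=\sum_{\kappa\in\cT}\ri U_\kappa e^{\ri\kappa\cdot x},\qquad f=\nu\sum_{\kappa\in\cT}\ri(1-\chi_\kappa)|\kappa|^{2\alpha}U_\kappa e^{\ri\kappa\cdot x},
\]
with $f=0$ for $t\ge T$. Since the cascade is closed, the only nonzero terms of $B(u,u)$ come from listed triads. So $u$ solves \eqref{dNS}, and $f=0$ if $\nu=0$.

On a compact subinterval of $[0,T)$, all but finitely many blocks have not yet reached their windows. They are $O(e^{-\ell})$ by \eqref{boot}. Since $\log N=o(\ell)$, the field $u$ is smooth on $[0,T)\times\bT^3$.

The factor $1-\chi_\kappa$ is supported in $[0,T-\frac12|I_j|]$, an interval of length at least $T/2$ on which $U_\kappa=O(e^{-\ell/2})$. Differentiating \eqref{ODE} shows that the derivative of $U_\kappa$ of any fixed order is bounded by a power of $N$, and the same is true of $\chi_\kappa$. By interpolation, each derivative of $(1-\chi_\kappa)U_\kappa$ is $O(N^Ce^{-\ell/4})$, with $C$ depending on its order. Hence $f\in C^\infty([0,\infty)\times\bT^3)$.

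Finally, each $U_\kappa$ is continuous on $[0,T]$. By \eqref{target}, for every generation,
\[
\liminf_{t\uparrow T}\|u(t)\|_s\ge|q_0|^s|U_{q_0}(T)|\gtrsim(N')^{s-Q/A}.
\]
The right-hand side tends to infinity with $g$. \qed

\appendix

\section{\bf Averaging on a Triangle}\label{app:av}

Let $Y=(Y_0,Y_1,Y_2)\in\bR^3\otimes\bR^2$. Let $S_l$ be the $3\times3$ matrix with entries $1$ at $(l+1,l+2)$ and $(l+2,l+1)$, and zeros elsewhere. On an interval $I$ consider
\be\label{avsys}
\dot Y=\Big((\tau\times)\otimes I_2+\sum_{l=0}^2S_l\otimes G_l\Big)Y,
\ee
where $\tau(t)\in\bR^3\setminus\{0\}$ and the $2\times2$ matrices $G_l(t)$ are smooth. Put $d=\tau/|\tau|$, $d_*=(1,0,0)$, $\cJ=(d_*\times)\otimes I_2$, and
\be\label{Mdef}
\mathsf M=2\sum_{l=0}^2d_{l+1}d_{l+2}\,G_l .
\ee

\begin{lemma}\label{lem:av}
Let $b_1=\sum|G_l|+|\dot\tau|/|\tau|$ and $b_2=\sum|\dot G_l|+|\ddot\tau|/|\tau|$. Suppose that $\sup_I|d-d_*|$ and
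\[
\delta:=\sup_I\frac{b_1}{|\tau|}+\int_I\frac{b_1^2+b_2}{|\tau|}\,\rd t
\]
are small. Then a linear change of unknown, within $O(\delta+|d-d_*|)$ of the identity, turns \eqref{avsys} into
\[
\dot Z=\big(\varpi(t)\cJ+\operatorname{diag}(\mathsf M,-\tfrac12\mathsf M,-\tfrac12\mathsf M)+E\big)Z,\qquad\varpi(t)\in\bR,\quad\int_I|E|\lesssim\delta .
\]
\end{lemma}

\begin{proof}
Let $W$ be the smallest rotation taking $d_*$ to $d$, and put $Y=(W\otimes I_2)\tilde Y$. Then $\tilde Y$ has the generator $|\tau|\cJ+R$, where
\[
R=\sum_lW^TS_lW\otimes G_l-W^T\dot W\otimes I_2,\qquad|R|\lesssim b_1,\qquad|\dot R|\lesssim b_1^2+b_2 .
\]
Let $\bar R$ be the mean of $e^{-\varphi\cJ}Re^{\varphi\cJ}$ over $\varphi\in[0,2\pi]$. The skew matrix $W^T\dot W$ averages to a multiple of $d_*\times$. The matrix $W^TS_lW$ is symmetric and trace-free, and its first diagonal entry is $d\cdot S_ld=2d_{l+1}d_{l+2}$. So it averages to $2d_{l+1}d_{l+2}\operatorname{diag}(1,-\frac12,-\frac12)$. Thus $|\tau|\cJ+\bar R$ has the required form.

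The map $H\mapsto[\cJ,H]$ is skew-adjoint, and $\bar R$ is the orthogonal projection of $R$ onto its kernel. Hence there is $H_0$, depending linearly on $R$, with $[\cJ,H_0]=\bar R-R$. Put $H=H_0/|\tau|$ and $\tilde Y=(I+H)Z$. Then $Z$ has the generator $|\tau|\cJ+\bar R+E$, where
\[
E=(I+H)^{-1}\big(RH-H\bar R-\dot H\big).
\]
Since $|H|\lesssim b_1/|\tau|$ and $|\dot H|\lesssim(b_1^2+b_2)/|\tau|$, the lemma follows.
\end{proof}

\section{\bf Optimality of the Dimension $\frac83$ in the Trilinear Estimate}\label{app:opt}

\begin{proposition}
Let $2<D<3$. Almost surely, for all large dyadic $M$ there are nonzero $u,v,w\in H^0_S$ with frequencies comparable to $M$ such that
\[
\ip{B(u,v),w}\gtrsim M^{1+\beta}\|u\|_0\|v\|_0\|w\|_0 .
\]
In particular, \eqref{lady} fails for $D>\frac83$.
\end{proposition}

\begin{proof}
Let $\mathcal B_1,\mathcal B_2$ be the balls of radius $M/100$ about $(M,0,0)$ and $(0,M,0)$, and let $\mathcal B_3=-\mathcal B_1-\mathcal B_2$. Let $X$ be the number of triads of $S$ in $\mathcal B_1\times\mathcal B_2\times\mathcal B_3$. Then $\bE X\asymp M^{3D-3}$. Two such triads share at most one mode, so $\operatorname{Var}X\lesssim\bE X+M^9M^{5(D-3)}\lesssim M^{-D}(\bE X)^2$. By Chebyshev's inequality and the Borel-Cantelli lemma, almost surely $X\gtrsim M^{3D-3}$ for all large $M$.

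On the points of $S$ in the three balls put, respectively,
\[
u_k=\ri P_k(0,1,0),\qquad v_m=\ri P_m(0,0,1),\qquad w_n=\ri P_n(0,0,1),
\]
and extend to the opposite balls by conjugation. Each triad contributes $\gtrsim M$ to \eqref{conv}, and each of the three norms is $\lesssim M^{D/2}$ by \eqref{card}. The quotient is therefore $\gtrsim M^{1+3D-3-3D/2}=M^{1+\beta}$.
\end{proof}

\end{document}
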